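\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ww}{w_{\max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\tn}[1]{\lVert #1\rVert_{\mathbb T}}
\newcommand{\down}{{\downarrow}}
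\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\vol}{vol}

\title{0-1 Knapsack in $O(n+w_{\max}^{1.921})$ Time, and Below $n\,w_{\max}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give faster exact algorithms for \emph{0-1 Knapsack} with $n$ items of weight at most $\ww$. Jin and Bringmann (2023) solved the problem in $\Ot(n+\ww^2)$ time. Since the refutation of the $(\min,+)$-convolution hypothesis, the exponent has been lowered to $1.9602$ with randomization and to $1.99986$ without it (Zhou 2026; Chen, Mao, and Zhang 2026). For small $n$ the best bound has remained $\Ot(n^{1.5}\ww)$ (He and Xu 2023).

We improve all three bounds with deterministic algorithms:
\begin{itemize}
\item 0-1 Knapsack can be solved in $O(n+\ww^{1.921})$ time.
\item For every $\eps>0$ there is a $\delta>0$ such that it can be solved in $O(n+\ww^{1+\eps}+n^{1-\delta}\ww)$ time.
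\end{itemize}
The second bound answers Jin's question about time $n\ww$ up to a factor $\ww^\eps$. It also beats Bellman's $O(nt)$ algorithm by a polynomial factor whenever $n$ and the capacity $t$ are polynomially related. The proof has two parts.
\begin{enumerate}
\item We reduce Knapsack, in almost linear time, to $(\min,+)$-convolutions of total length $\ww^{1+\eps}$ in which one array has at most $n$ finite entries. The reduction extends to bounded integer programs with a fixed number of constraints.
\item We adapt the subset-convolution approach to 3SUM so that it computes all entries of a $(\min,+)$-convolution at once, deterministically, and keeps a polynomial saving when one array is very sparse.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

An instance of \emph{0-1 Knapsack} consists of a capacity $t$ and $n$ items with positive integer weights $w_i$ and profits $p_i$. The task is to find the largest total profit of a set of items whose total weight is at most $t$. Bellman's dynamic program \cite{Bel} does this in $O(nt)$ time. The capacity can be almost $n$ times the largest weight $\ww$, so one would like bounds in terms of $n$ and $\ww$ alone.

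A sequence of proximity arguments led from $O(n+\ww^3)$ \cite{PRW} through $\Ot(n+\ww^{12/5})$ \cite{CLMZ} to the deterministic $O(n+\ww^2\log^4\ww)$ algorithm of Jin \cite{Jin} and the concurrent $\Ot(n+\ww^2)$ algorithm of Bringmann \cite{Bri}. Vaughn \cite{Vau} later saved one logarithm. The exponent $2$ was optimal under the $(\min,+)$-convolution hypothesis \cite{CMWW,KPS}, but Alman and Vassilevska Williams \cite{AV} have refuted that hypothesis. Zhou \cite{Zhou} then solved Knapsack in randomized time $\Ot(n+\ww^{1.961})$. Chen, Mao, and Zhang \cite{CMZc} showed that a convolution exponent $\rho$ gives the Knapsack exponent $\max\{\rho,3/2\}+\eps$. This yields the best exponents known to us: $1.9602$ for randomized and $1.99986$ for deterministic algorithms.

Two gaps remain. First, $1.9602$ arises as $1+\alpha/2$, where $\alpha\approx1.9203$ is Wang's exponent for deciding 3SUM \cite{Wang}. Half of the saving is lost in passing from one answer to all entries of a convolution. Second, none of these algorithms helps when $n$ is much smaller than $\ww$. There the best bound is $\Ot(n^{1.5}\ww)$, due to He and Xu \cite{HX}. The first open problem of \cite{Jin} asks for $\Ot(n\ww)$, which is what Bellman's algorithm achieves when only a few items fit into the knapsack.
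\begin{center}
\emph{Main question: Can 0-1 Knapsack be solved in time $n\ww$, or polynomially faster?}
\end{center}

\subsection{Our contribution}

We recover almost all of the lost saving, and we go below $n\ww$ in every polynomial regime.

\begin{theorem}\label{thm:main}
0-1 Knapsack has deterministic algorithms with the following running times:
\begin{enumerate}
\item[(i)] $O(n+\ww^{1.921})$;
\item[(ii)] $O(n+\ww^{1+\eps}+n^{1-\delta}\ww)$, for every constant $\eps>0$ and some $\delta=\delta(\eps)>0$.
\end{enumerate}
\end{theorem}

In particular, the time is always $O(n\ww^{1+\eps})$. Since $\ww\le t$, bound (ii) is polynomially smaller than $nt$ whenever $n$ and $t$ are polynomially related. By the transformation in \cite[Section 4]{PRW}, both bounds also hold with the largest profit in place of $\ww$. We describe how to compute optimal values; solutions are recovered by tracing back through the stored tables.

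Theorem~\ref{thm:main} combines a reduction with an algorithm. Call a $(\min,+)$-convolution \emph{$h$-sparse} if one of its two arrays has at most $h$ finite entries. Throughout, $\ell$ bounds the bit length of the input numbers and the logarithm of the input size.

\begin{theorem}\label{thm:reduction}
Fix $m\ge1$ and $\eps>0$. Suppose that $h$-sparse convolutions of length $N$ can be computed in time $N\tau(h,N)\ell^{O(1)}$, where $\tau\ge1$ is nondecreasing in both arguments. Consider
\[
\min\{c\cdot x:\ Ax=b,\ 0\le x\le u,\ x\in\Z^n\},
\]
where the integer matrix $A$ has $m$ rows, $h$ distinct columns, and entries of absolute value at most $W$. After sorting the variables by column and cost and taking prefix sums, this program can be solved in time $W^{m+\eps}\tau(h,W^m)\ell^{O(1)}$, simultaneously for all $b$ within $\ell_\infty$-distance $W$ of a given integer point. The reduction is deterministic.
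\end{theorem}

\begin{theorem}\label{thm:conv}
An $h$-sparse convolution of length $N$ can be computed deterministically in time
\begin{enumerate}
\item[(i)] $N^{1.9209}\ell^{O(1)}$;
\item[(ii)] $(N^{1+\eps}+h^{1-\delta}N)\ell^{O(1)}$, for every constant $\eps>0$ and some $\delta=\delta(\eps)>0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ip}
For every fixed $m$ and $\eps>0$ there is a $\delta>0$ such that the programs of Theorem~\ref{thm:reduction}, which include Bounded Knapsack, can be solved deterministically in time
\[
\big(n+\min\{W^{1.921m},\ W^{m+\eps}+n^{1-\delta}W^m\}\big)\ell^{O(1)}.
\]
\end{corollary}

For $m=1$ and dense arrays, Theorem~\ref{thm:reduction} has the optimal exponent, whatever the exponent of convolution turns out to be. Indeed, take items of weight $10N+i$ and cost $F[i]$, and items of weight $13N+j$ and cost $G[j]$. The optimum for the target $23N+k$ is then the $k$-th entry of the convolution of $F$ and $G$.

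\paragraph*{Relation to earlier work.}
The closest predecessors of Theorem~\ref{thm:reduction} are \cite{CMZb,Zhou,CMZc}, which build on the Subset Sum algorithms of \cite{CMZa,JM}. Those papers already use Macbeath regions of the fractional cost function, reserves of items that repair rounding errors, and recursive lifts to higher dimension. We use all three ideas. Our recursion differs in two ways. It solves only $W^{O(\eps)}$ linear programs per subproblem, whereas \cite{CMZc} tabulates the fractional cost function, which causes the exponent $3/2$. It also replaces structure theorems for progressions by a short Fourier argument. As a result, all work outside the convolutions is almost linear, and the convolutions are sparse.

Theorem~\ref{thm:conv} follows the approach to 3SUM through subset convolution of Chan, Itakura, Ma, and Yu \cite{CIMY}, which simplifies \cite{AV} and can also report all answers. We know Wang's ``weighted-cache'' algorithm only through its use in \cite{Zhou,CMZc}. Its exponent is slightly below ours, and it may well contain the weighted count of Lemma~\ref{lem:down}. We claim no priority for that step, and no improvement for deciding 3SUM. What we add is a deterministic algorithm for all entries at nearly that exponent, and the sparse case.

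\subsection{Technical overview}

\paragraph*{Wide windows.}
We solve for all targets in a window that is $M\approx\ww^\eps$ times wider than an item. Suppose that on some set of items the optimum differs from a known reference solution in only $O(M)$ places. Then these items can be deleted, and put back later with $M^{O(1)}$ sparse convolutions. This widens the window by only a constant factor. The recursion has constant depth and deletes every item in this way. The references are optimal fractional solutions at the points of a coarse grid.

\paragraph*{Two ways to make progress.}
Suppose that, apart from a few changes, the optimum costs little more than its reference. Then all its changes lie in a thin Macbeath region, and we recurse on the items that are small relative to that region. A Vitali covering keeps the total volume of the new windows linear.

Otherwise rounding is expensive, and we show that a character $\xi$ is responsible: the numbers $\xi\cdot a_i$ are so close to integers that their total distance, over the changes made by the optimum, is small. We append the nearest integer as a new coordinate. This barely enlarges the window, but greatly reduces the number of lattice points available to an item. We find $\xi$ with one FFT.

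\paragraph*{Convolution from selected coefficients.}
After scaling, we must decide for each $k$ whether $F[i]+G[k-i]=C[k]$ for some $i$. Reducing modulo a prime near $P$ leaves about $h/P$ candidates per output. We distribute the candidates over queries that contain very few candidates each. The number of candidates in a query is a coefficient of a product of two multivariate polynomials, and only a $1/P$ fraction of the coefficients is needed.

Selected coefficients can be computed in time proportional to the number of monomials that divide a selected monomial. If small exponents are more frequent than large ones, this is polynomially less than the number of all coefficients. Multilinear monomials give Theorem~\ref{thm:conv}(i), and monomials with large exponents give (ii).

\subsection{Further related works}

For Subset Sum, Pisinger \cite{Pis} achieved $O(n\ww)$ time, and $O(n+\ww^{1+o(1)})$ is now known \cite{JM,CMZa}. Faster Knapsack algorithms exist when the profits are also small \cite{BDP}. A recent preprint \cite{Fast} improves Bellman's algorithm on every instance by a factor $\Theta(\log\log n/\log\log\log n)$. For integer programs without upper bounds, the connection with convolution goes back to Jansen and Rohwedder \cite{JR}.

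\subsection{Open problems}

Our results fall short in two respects.
\begin{itemize}
\item For $n=\ww^{o(1)}$ we do not obtain $\Ot(n\ww)$. Can the factor $W^\eps$ in Theorem~\ref{thm:reduction} be made polylogarithmic?
\item Our $\delta$ tends to zero with $\eps$. Is time $O(n+n^{1-\delta}\ww^{1+o(1)})$ possible for an absolute constant $\delta>0$?
\end{itemize}

\subsection*{Paper organization}
Section~\ref{sec:prelim} collects notation and standard tools. Section~\ref{sec:algo} proves Theorems~\ref{thm:main} and~\ref{thm:reduction}, assuming a decomposition lemma and Theorem~\ref{thm:conv}. These are proved in Sections~\ref{sec:decomp} and~\ref{sec:conv}, which are independent of each other.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and definitions}

We work on a word RAM. For Theorem~\ref{thm:main}, words have $\Theta(\log(n+\ww))$ bits and a profit occupies $O(1)$ words. The \emph{convolution} of arrays $F,G$ with entries in $\Z\cup\{\infty\}$ is $(F\star G)[k]=\min_{i+j=k}(F[i]+G[j])$.

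For a function $a$ on items and a set $X$ of items, put $a(X)=\sum_{i\in X}a_i$. We write $x^+=\max\{x,0\}$, and $\tn{x}$ for the distance from $x$ to the nearest integer. A \emph{body} is a compact convex set with nonempty interior that is symmetric about the origin. The norm with unit ball $\cK$ is $\|\cdot\|_{\cK}$. All parallelepipeds are centered at the origin.

\subsection{Computation in fixed dimension}

\begin{lemma}[\cite{GLS,LLL}]\label{lem:tools}
Fix the dimension $d$. There is a constant $C_0$ such that each of the following takes $\ell^{O(1)}$ time and oracle calls, when all affine functions and facets involved have $\ell$-bit descriptions.
\begin{enumerate}
\item[(a)] Minimize a maximum of affine functions over $\R^d$ or over an explicit polytope, or find a direction in which it is unbounded below. The oracle returns a maximal affine function at a given point.
\item[(b)] Given a separation oracle for a polytope body $\cK$, find a parallelepiped $P$ with $\cK\subseteq P\subseteq C_0\cK$.
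\item[(c)] Given a parallelepiped $P$, find $T\in GL_d(\Z)$ and $r_1,\dots,r_d>0$ with $TP\subseteq\prod_j[-r_j,r_j]\subseteq C_0TP$.
\end{enumerate}
\end{lemma}
Parts (a) and (b) are the ellipsoid method and its L\"owner--John variant \cite[Chapters 4 and 6]{GLS}. For (c), take an LLL-reduced basis $u_1,\dots,u_d$ of $\Z^d$ with respect to $P$. It satisfies $\|\sum_jx_ju_j\|_P=\Theta(\max_j|x_j|\,\|u_j\|_P)$.

\section{Algorithm for 0-1 Knapsack}\label{sec:algo}

We first derive the main theorem from its two ingredients.

\begin{proof}[Proof of Corollary~\ref{cor:ip} and Theorem~\ref{thm:main} assuming Theorems~\ref{thm:reduction} and~\ref{thm:conv}]
Put $V=W^m$. The choice $\tau=N^{0.9209}$ gives the first bound of the corollary. The choice $\tau=N^{\eps_1}+h^{1-\delta_1}$ gives time $V^{1+\eps_2}(V^{\eps_1}+n^{1-\delta_1})\ell^{O(1)}$, where $\eps_2>0$ may be chosen after $\delta_1$. Take $\eps_1=\eps/(3m)$ and $\eps_2=\eps_1\delta_1/3$. If $n\le V^{\eps_1}$, the factor in front of $\ell^{O(1)}$ is $O(V^{1+3\eps_1})$. Otherwise it is $O(V^{1+3\eps_1}+n^{1-\delta_1/2}V)$. Both cases, and the first bound, have a power of $V$ to spare.

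For 0-1 Knapsack, if $n\ge\ww^3$ then the algorithm of \cite{Jin} takes $O(n)$ time. Otherwise $\ell=O(\log\ww)$, so the spare power absorbs $\ell^{O(1)}$, and radix sort takes $O(n+\ww)$ time. Unless all items fit, an optimal solution has weight in $(t-\ww,t]$. Apply Theorem~\ref{thm:reduction} with costs $-p_i$ to these targets.
\end{proof}

\subsection{Windows and the decomposition lemma}

We turn to Theorem~\ref{thm:reduction}. Regard variable $i$ as $u_i$ identical items. Fix $\gamma\le1/2$ with $1/\gamma$ an integer, and put $V_0=W^m$ and $d^*=m+1+1/\gamma$. We use four scales,
\begin{equation}\label{eq:scales}
K,\qquad L=K^{d^*+1},\qquad\Gamma=L^{d^*+3},\qquad M=\Gamma^{3/\gamma},
\end{equation}
where $K$ is the least integer with $M\ge V_0^\gamma$ and $K\ge C\ell^C$. Thus $M\le V_0^\gamma\ell^{O(1)}$. In Sections~\ref{sec:algo} and~\ref{sec:decomp}, hidden constants depend only on $d^*$, and $\Ot$ hides a fixed power of $\ell+\log M$. The constant $C$ is so large that $K$ exceeds every hidden factor.

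\begin{prob}[\textsc{Window}]\label{prob:window}
We are given a dimension $d\ge0$ and positive integers $V_1,\dots,V_d$. They define the norm $\|v\|=\max_j|v_j|/V_j$, with unit ball $\cB$ and dual norm $\|\xi\|_*=\sum_jV_j|\xi_j|$. We are also given a center $b_0\in\Z^d$ and a set $I$ of items with vectors $a_i\in\Z^d\cap\cB$ and integer costs $c_i$. Compute
\[
\opt(t)=\min\{c(X):X\subseteq I,\ a(X)=t\}
\]
for every integer point $t$ of the \emph{window} $b_0+M\cB$.
\end{prob}

Items with the same vector form a \emph{class}. Each class is ordered by cost and is accessed through its prefix sums, so copies are never expanded. For an instance we write
\[
V=V_1\cdots V_d,\qquad N=M^dV,\qquad\Psi=NV^\gamma .
\]
There are $O(V)$ classes and $O(N)$ targets. The input has potential $\Psi_0=M^mV_0^{1+\gamma}\le M^{d^*}$. Every instance in the recursion will have $\Psi\le\Psi_0$, and hence $d\le d^*$.

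\begin{definition}[Branches]
A \emph{branch} of an instance consists of
\begin{itemize}
\item a set $Z\subseteq I$ that is a prefix of every class;
\item a set $I'\subseteq I$ of \emph{light} items that is an interval of every class;
\item a \textsc{Window} instance on $I'$, the \emph{child}, with the same costs and classes but new vectors $a_i'$, together with a linear map that sends each $a'_i$ to $a_i$.
\end{itemize}
The branch \emph{serves} $X\subseteq I$ if $X$ is a prefix of every class, $|(X\triangle Z)\setminus I'|\le C_1M$, and $a'(X\cap I')$ lies in the window of the child. Here $C_1$ is a large constant. Parameters of the child are primed.
\end{definition}

\begin{lemma}[Decomposition]\label{lem:decomp}
Given an instance with $d\ge1$ and $\Psi\le\Psi_0$, we can compute at most $M$ branches in $O(MN)$ time such that:
\begin{enumerate}
\item every feasible target in the window has an optimal solution that is served by some branch;
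\item every child has $\Psi'=O(\Psi/K)$, and the sum of $\Psi'$ over all children is $O(\Psi)$.
\end{enumerate}
\end{lemma}

\subsection{Putting the other items back}

The next lemma is a deterministic form of color-coding \cite{AYZ}.

\begin{lemma}\label{lem:heavy}
Given a branch and the answers to its child, we can compute for every target $t$ an upper bound on $\opt(t)$ that is at most $c(X)$ for every served set $X$ with $a(X)=t$. This takes $O(M^5)$ convolutions that are $h$-sparse and of length $O(N)$, and $\Ot(M^5N+N')$ further time.
\end{lemma}
\begin{proof}
Let $k=C_1M$ and $H=I\setminus I'$. All tables are indexed by the integer points of $b_0+(M+k)\cB$. Map the answers of the child to $\Z^d$, shift them by $a(Z\cap H)$ and $c(Z\cap H)$, and keep the least value at each point. If $X$ is served, this table accounts for $(X\cap I')\cup(Z\cap H)$. It remains to toggle the at most $k$ items of $(X\triangle Z)\cap H$, and no partial sum of these toggles leaves the table.

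Since $X$ and $Z$ are prefixes, the items to toggle are among the last $k$ items of $Z\cap H$ and the first $k$ items of $H\setminus Z$ in each class. Number these $n'=O(MV)$ items. The product of the differences of any $k$ of the numbers has at most $k^2\log_2n'$ prime factors. So one of the first $\lfloor k^2\log_2n'\rfloor+1$ primes separates all $k$ numbers.

For each of these primes, start from the initial table and color the items by their residues. For each color in turn, update the table by toggling at most one item of that color. This is a $d$-dimensional convolution with an array that has at most $2h+1$ finite entries. Mixed-radix indexing turns it into three $h$-sparse convolutions of length $O(N)$. Return the minimum over the primes. No item is toggled twice, so every value is attained by a solution. The total number of colors is $\Ot(k^4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction} assuming Lemma~\ref{lem:decomp}]
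If $d=0$, the answer is the sum of the negative costs. Otherwise compute the branches, solve the children recursively, apply Lemma~\ref{lem:heavy}, and take the minimum over the branches. This is correct by the first part of Lemma~\ref{lem:decomp}.

Each step divides $\Psi$ by at least $\sqrt K$, and $\Psi_0=K^{O(1)}$. So the depth is constant, and the sum of $\Psi$ over all instances is $O(\Psi_0)$. Costs never change, so all table entries have $O(\ell)$ bits. Splitting arrays into blocks of length $V_0$ when necessary, a convolution of length $O(N)$ takes time $N(\Psi_0/V_0)\tau(h,V_0)\ell^{O(1)}$. The total time is therefore
\[
M^6(\Psi_0/V_0)^2\,V_0\,\tau(h,V_0)\,\ell^{O(1)}\le V_0^{1+(8+2m)\gamma}\,\tau(h,V_0)\,\ell^{O(1)}.
\]
Take $\gamma$ small enough.
\end{proof}

\section{Decomposing a window}\label{sec:decomp}

This section proves Lemma~\ref{lem:decomp}. Put $\rho=M/K$ and $E=L^d$. By \eqref{eq:scales}, $E\le\rho/2$.

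We specify a branch by $Z$, $I'$, integer vectors $a'_i\in\Z^{d'}$ that extend the $a_i$, and a parallelepiped $P'$ containing them. Change coordinates by Lemma~\ref{lem:tools}(c). A coordinate with $r_j<1$ vanishes on all $a'_i$, and we \emph{drop} it. For the others put $V'_j=\lceil r_j\rceil$. Center the child at $a'(Z\cap I')$. Its window then contains $a'(X\cap I')$ whenever $a'(X\cap I')-a'(Z\cap I')\in MP'$. Moreover,
\begin{equation}\label{eq:child}
V'=O\Big(\prod_{r_j\ge1}r_j\Big)=O(|P'\cap\Z^{d'}|),\qquad\prod_{j=1}^{d'}r_j=O(\vol P').
\end{equation}

\subsection{Pivots and Macbeath regions}

For each of the $2d$ vectors $\pm V_je_j$, add a new class of $M$ \emph{dummy} items of cost $1+\sum_i|c_i|$. Dummies are never light, and we omit them from $Z$ when we output a branch. We then perturb all costs by the following lemma, proved in Appendix~\ref{app:ties}. The perturbed costs are used only in this section.

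\begin{lemma}[Breaking ties]\label{lem:ties}
There are integer costs $\hat c_i$ of $\Ot(1)$ bits, with prefix sums computable in $\Ot(1)$ time, that increase strictly along every class and satisfy the following. If $c(X)<c(Y)$ then $\hat c(X)<\hat c(Y)$. For every $\lambda\in\R^d$, at most $d$ items have $\hat c_i=\lambda\cdot a_i$.
\end{lemma}

Fix a feasible target $t$ in the window, and let $X$ minimize $\hat c$ subject to $a(X)=t$. Then $X$ contains no dummy, is optimal for $c$, and is a prefix of every class. We will construct branches, without knowing $t$ or $X$, one of which serves $X$.

The fractional cost function is
\[
\varphi(y)=\min\Big\{\sum_i\hat c_ix_i:\sum_ix_ia_i=y,\ 0\le x_i\le1\Big\}
=\max_\lambda\Big(\lambda\cdot y-\sum_i(\lambda\cdot a_i-\hat c_i)^+\Big).
\]
It is convex, and the dummies make it finite on $t+M\cB$. Binary search in each class and Lemma~\ref{lem:tools}(a) give $\varphi(y)$ and an optimal $\lambda$, or a hyperplane separating $y$ from the domain, in $\Ot(V)$ time.

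Take a grid of $O(K^d)$ points in $b_0+2M\cB$ such that every point of the window is within distance $\rho/200$ of the grid. For each grid point $y$ with $\varphi(y)<\infty$, compute an optimal $\lambda$ and put
\[
Z=\{i:\hat c_i<\lambda\cdot a_i\},\qquad b=a(Z).
\]
Then $\hat c(Z)=\varphi(b)$, and $\|b-y\|\le d$ by Lemma~\ref{lem:ties}. If $\varphi$ is finite on $b+\rho\cB$, we call $b$, together with $\lambda$ and $Z$, a \emph{pivot}. Some pivot satisfies $\|t-b\|\le\rho/100$.

Relative to a pivot, put $\bar c_i=|\hat c_i-\lambda\cdot a_i|$. Put $\bar a_i=-a_i$ for $i\in Z$ and $\bar a_i=a_i$ otherwise. For any set $\Delta$ of \emph{flips},
\[
a(Z\triangle\Delta)=b+\bar a(\Delta),\qquad\hat c(Z\triangle\Delta)=\varphi(b)+\lambda\cdot\bar a(\Delta)+\bar c(\Delta).
\]
Hence $g(v)=\varphi(b+v)-\varphi(b)-\lambda\cdot v$ is the least $\bar c$-cost of fractional flips with sum $v$. It is convex and nonnegative, and $g(0)=0$. The \emph{Macbeath region} at a point $y$ and height $D$ is
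\[
\cM(y,D)=\{v:\varphi(y+v)+\varphi(y-v)-2\varphi(y)\le D\}.
\]
At the pivot the condition reads $g(v)+g(-v)\le D$. Let
\[
D_b=\max_{v\in\rho\cB}\big(g(v)+g(-v)\big).
\]
The maximum is attained at a vertex, so it is easy to compute. It is positive because at most $d<\rho$ flips are free. For $D\ge D_b$, the region $\cM(b,D)$ is a body containing $\rho\cB$, and we write $\|\cdot\|_{b,D}$ for its norm.

\begin{lemma}\label{lem:mac}
Let $b$ be a pivot, $D\ge D_b$, and $\cM=\cM(b,D)$.
\begin{enumerate}
\item[(a)] If $\bar c(\Delta)\le D$ and $\bar a(\Delta)\in\cM$, then $\sum_{i\in\Delta}\|a_i\|_{b,D}\le6d$.
\item[(b)] If $u\in\cM/2$, then $\cM/3\subseteq\cM(b+u,D)\subseteq3\cM$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $v=\bar a(\Delta)$, and let $v_1$ be the sum over a subset of $\Delta$. Each of $g(v_1)$, $g(v-v_1)$, $g(-v)$ is at most $D$. By convexity, $g(v_1/2)\le D/2$ and $g(-v_1/2)\le(g(v-v_1)+g(-v))/2\le D$. So $v_1/3\in\cM$. In an Auerbach basis, $\|\cdot\|_{b,D}$ lies between the $\ell_\infty$ and $\ell_1$ norms. Apply the bound on $v_1$ to the flips whose $j$-th coordinate is positive, and to those where it is negative. Then sum over $j$.

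(b) For $v\in\cM$ we have $g(u+v/2)+g(u-v/2)\le g(2u)+D/2\le3D/2$. A second difference is convex in $v$ and vanishes at $0$, so $v/3\in\cM(b+u,D)$. Conversely, if $v\in\cM(b+u,D)$, then
\[
g(v/2)+g(-v/2)\le\tfrac12\big(g(u+v)+g(u-v)\big)+g(-u)\le D/2+g(u)+g(-u)\le D.\qedhere
\]
\end{proof}

Now fix a pivot with $\|t-b\|\le\rho/100$ and let $\Delta=X\triangle Z$. Let $\Delta^{\rm top}$ consist of the $E$ flips of $\Delta$ with largest $\bar c_i$, or of all flips if there are fewer. Put $\Delta'=\Delta\setminus\Delta^{\rm top}$. Since $\|\bar a(\Delta')\|\le\rho/100+E\le\rho$, Lemma~\ref{lem:mac}(a) gives
\begin{equation}\label{eq:var}
\sum_{i\in\Delta'}\|a_i\|_{b,D}=O(1)\qquad\text{whenever }D\ge\max\{D_b,\bar c(\Delta')\}.
\end{equation}
We call $X$ \emph{regular} if $\bar c(\Delta')\le D_b$.

\subsection{Branches for regular solutions}

For each pivot $b$, compute a parallelepiped $P_b$ with
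\[
\cM(b,D_b)\cap M\cB\ \subseteq\ P_b\ \subseteq\ C_0\big(\cM(b,D_b)\cap M\cB\big).
\]
Scan the pivots in order of decreasing $D_b$. Select $b$ if its \emph{cell} $b+P_b/(20C_0)$ misses all cells selected so far. For each selected pivot, output the branch with its set $Z$, light items $I'=\{i\in I:a_i\in P_b/M\}$, vectors $a'_i=a_i$, and $P'=C_2P_b/M$. Here $C_2$ is a large constant.

\begin{lemma}\label{lem:geo}
If $X$ is regular, one of these branches serves it. Each child has $\Psi'=O(\Psi/K)$, and their potentials sum to $O(\Psi)$.
\end{lemma}
\begin{proof}
The cell of our pivot $b$ shares a point $y$ with the cell of a selected pivot $b'$ with $D:=D_{b'}\ge D_b$. By Lemma~\ref{lem:mac}(b),
\[
\cM(b,D)\subseteq3\cM(y,D)\subseteq9\cM(b',D),\qquad\text{and so}\qquad b-b'\in\tfrac12\cM(b',D).
\]
Let $Z'$ be the set of $b'$. Since $\hat c(Z)=\varphi(b)$, the flips $Z\triangle Z'$ have the least possible cost relative to $b'$ for their sum $b-b'$. That cost is at most $D$, so Lemma~\ref{lem:mac}(a) applies to them. We combine this with \eqref{eq:var} and the bound $\|a_i\|_{b,D}\le1/\rho$ on $\Delta^{\rm top}$, and get
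\[
\sum_{i\in X\triangle Z'}\|a_i\|_{b',D}=O(1).
\]
An item that is neither light nor a dummy has $\|a_i\|_{b',D}>1/M$. So $O(M)$ items of $X\triangle Z'$ are not light. The sum $v$ of the light flips satisfies $\|v\|_{b',D}=O(1)$. It also satisfies $\|v\|\le\|t-b'\|+O(M)=O(M)$. Thus $v\in C_2P_{b'}=MP'$, and $X$ is served.

For the potentials, $P'\subseteq O(1)\cB$ gives $V'=O(V)$ by \eqref{eq:child}. Also $MP'\supseteq\rho\cB$ contains the unit vectors, so $Mr_j\ge1$ even for a dropped coordinate. Hence $N'=O(\prod_jMr_j)=O(\vol P_b)$. The selected cells are disjoint and lie in $b_0+O(M)\cB$, so these volumes sum to $O(N)$.

Finally, if $v\in\rho\cB$ attains $D_b$, then $2v\notin\cM(b,D_b)$. So $\cM(b,D_b)$ lies in a slab $\{x:|\xi\cdot x|\le2\rho\|\xi\|_*\}$ with $\xi\ne0$. This slab contains an $O(\rho/M)$ fraction of the volume of $M\cB$. Therefore $N'=O(N/K)$.
\end{proof}

\subsection{Irregular solutions produce a character}

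Given a pivot and a height $D\ge D_b$, compute a parallelepiped $P$ with $P\subseteq\cM(b,D)\subseteq C_0P$. Define the \emph{size} of item $i$ as
\[
\kappa_i=\bar c_i/D+\|a_i\|_P .
\]
Say that $\xi\in\R^d$ is \emph{$\theta$-major} if $\|\xi-\alpha\|_*\le\theta$ for some $\alpha\in\Q^d$ whose order modulo $\Z^d$ is at most $L$. Put $\sigma=L\Gamma/M$, so that $\sigma\le\Gamma^{-4}$.

\begin{lemma}\label{lem:char}
If $D\ge D_b$ and $\bar c(\Delta')>D/2$, then some $\xi$ that is not $2\sigma$-major satisfies
\begin{equation}\label{eq:char}
\sum_i\big(\tn{\xi\cdot a_i}-\Gamma\kappa_i/4\big)^+\le\Gamma/4 .
\end{equation}
\end{lemma}
\begin{proof}
Suppose that every $\xi$ satisfying \eqref{eq:char} is $2\sigma$-major. We construct a solution cheaper than $X$. The construction is not part of the algorithm.

\paragraph*{Reserving items.}
Let $\hat n$ be the number of items, including dummies. The number of possible sums of flips is at most $U=\prod_j(2\hat nV_j+1)$. Put
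\[
s=\lceil\log_2U\rceil+2d+2,\quad j^*=\lceil\log_2\hat n\rceil,\quad G=2Es(j^*+1),\quad\Gamma_0=20G\log_2U .
\]
Since $\Gamma_0=\Ot(E)$, we have $L^2\Gamma_0\le\Gamma/4$.

In each phase $j=0,\dots,j^*$ we build $2Es$ disjoint \emph{groups} of items, one after another. A group starts empty, with set of subset sums $S=\{0\}$. While some unused item $i$ satisfies
\[
|(S+\bar a_i)\setminus S|\ge(2^{-j}+\Gamma_0\kappa_i)|S|,
\]
add it to the group and replace $S$ by $S\cup(S+\bar a_i)$. We have $|S|\le U$, and $\log_2(1+x)\ge x$ on $[0,1]$. So the quantities $2^{-j}+\Gamma_0\kappa_i$ sum to at most $\log_2U$ over each group.

Let $J$ be the union of all $G$ groups. Let $j(i)$ be the phase in which item $i$ is used, with $j(i)=j^*+1$ for $i\notin J$, and put $\omega_i=2^{1-j(i)}$. Then
\begin{equation}\label{eq:J}
\kappa(J)\le1/20,\qquad\sum_i\omega_i\le2G\log_2U+1\le\Gamma_0 .
\end{equation}
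Let $\Xi$ be the set of $\xi$ with $\tn{\xi\cdot a_i}\le\omega_i+\Gamma_0\kappa_i$ for all $i$.

Suppose that $\xi$ violates this inequality at item $i$. Then $j(i)\ge1$, and every group of phase $j(i)-1$ was finished while $i$ was unused. So the set $S$ of such a group satisfies $|(S+\bar a_i)\setminus S|<\tn{\xi\cdot a_i}\,|S|$. Let $\mu_S$ be the uniform distribution on $S$. Since $|1-e^{2\pi\mathrm ix}|\ge4\tn{x}$,
\begin{equation}\label{eq:half}
|\widehat{\mu_S}(\xi)|\le\frac{\|\mu_S(\cdot-\bar a_i)-\mu_S\|_1}{4\tn{\xi\cdot a_i}}\le\frac12 .
\end{equation}

\paragraph*{A common denominator.}
By \eqref{eq:J}, a sum of at most $L^2$ elements of $\Xi$ satisfies \eqref{eq:char}, so it is $2\sigma$-major. For each $\xi\in\Xi$ choose a point $\alpha_\xi$ of order at most $L$ within distance $2\sigma$. We claim that the least common multiple $q$ of these orders is at most $L$.

If not, add elements greedily to get at most $\log_2L+1$ points $\alpha_\xi$ whose orders have least common multiple $q'\in(L,L^2]$. The finite abelian group that they generate modulo $\Z^d$ has an element of order $q'$. Write it as $\alpha=\sum_\xi k_\xi\alpha_\xi$ with $0\le k_\xi<L$. Then $\sum_\xi k_\xi\xi$ is a sum of at most $L^2$ elements of $\Xi$, and it is within distance $2L^2\sigma$ of $\alpha$. But $\alpha$ has distance at least $L^{-3}$ from every point of order at most $L$, and $L^{-3}-2L^2\sigma>2\sigma$. This contradiction proves the claim. Consequently,
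\begin{equation}\label{eq:flat}
\tn{\xi\cdot v}\le2\sigma\|v\|\qquad\text{for all }\xi\in\Xi,\ v\in q\Z^d .
\end{equation}

\paragraph*{Absorbers.}
Divide the groups into $2E$ \emph{blocks}, each with $s$ groups from every phase. For a block, let $\mu$ be the convolution of the distributions $\mu_S$ of its groups. It is supported on subset sums of the block, so $\|\mu\|_2^2\ge1/U$. By \eqref{eq:half}, $|\widehat\mu|\le2^{-s}$ outside $\Xi$.

Let $R=d+E$ and $A_k=\{v\in q\Z^d:\|v\|\le kR\}$. Note that $|A_2|\le3^d|A_1|$. For $v\in A_2$, Parseval's identity and \eqref{eq:flat} give
\[
\|\mu(\cdot+v)-\mu\|_2^2\le(8\pi\sigma R)^2\|\mu\|_2^2+4^{1-s}<\tfrac12\,3^{-d}\,\|\mu\|_2^2 .
\]
Sum this over $v\in A_2$, and keep only the terms $\mu(x)^2$ with $\mu(x+v)=0$. We find a point $x$ such that $\mu(x+v)=0$ for fewer than $|A_1|/2$ vectors $v\in A_2$.

Pair up the blocks into $E$ \emph{absorbers}. Let $x,x'$ be the points found for the two blocks of an absorber, and let $v\in A_1$. By counting, some $v'\in A_1$ makes $x+v'$ a subset sum of the first block and $x'+v-v'$ a subset sum of the second. So every point of $x+x'+A_1$ is a subset sum of the absorber. Fix a \emph{base subset} of the absorber with sum $x+x'$.

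\paragraph*{A cheaper solution.}
Write $\cM=\cM(b,D)$. Let $\cK$ be the convex set of sums of fractional flips that avoid $J$ and have $\bar c$-cost at most $D$. Every point of $\cM$ is a sum of fractional flips of cost at most $D$, and by \eqref{eq:J} the part in $J$ lies in $\cM/20$. Thus $\cM\subseteq\cK+\cM/20$. Comparing support functions gives $\frac{19}{20}\cM\subseteq\cK$.

Let $\Delta_J$ be the union of the base subsets. Then
\[
t-b-\bar a(\Delta_J)\ \in\ \big(\tfrac1{100}+\tfrac1{20}\big)\cM\ \subseteq\ \cK/9 .
\]
So this vector is a sum of fractional flips outside $J$ of cost at most $D/9$. A vertex solution has at most $d$ fractional entries. Round them down and add $\Delta_J$. We obtain a set $\Delta_0$ with $\bar c(\Delta_0\setminus J)\le D/9$ whose error $\bar a(\Delta)-\bar a(\Delta_0)$ has norm at most $d$.

Toggling all items of $\Delta\triangle\Delta_0$ in $\Delta_0$ would remove the error. Let $\Theta\subseteq\Delta\triangle\Delta_0$ be a minimal set whose toggling puts the error in $q\Z^d$. Any $q^d$ vectors have a nonempty subset with sum in $q\Z^d$, so $|\Theta|<q^d\le E$. After toggling $\Theta$, the error lies in $A_1$. Some absorber is disjoint from $\Theta$, and we replace its base subset so as to cancel the error.

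The resulting flips have sum $\bar a(\Delta)$. They all lie in $J$, in $\Delta_0\setminus J$, or in $\Theta\cap\Delta$. So their cost is at most
\[
D/20+D/9+\bar c(\Delta^{\rm top})<\bar c(\Delta')+\bar c(\Delta^{\rm top})=\bar c(\Delta).
\]
This contradicts the choice of $X$.
\end{proof}

\subsection{Branches for irregular solutions}

Call a non-dummy item \emph{cheap} if $\kappa_i\le1/M$. The cheap items form an interval of every class.

\begin{lemma}\label{lem:search}
Given a pivot and a height, in $\Ot(\Gamma N)$ time we can either report failure or find a point $\xi'$ that is not $\sigma$-major and satisfies
\begin{equation}\label{eq:found}
\sum_{i\ \mathrm{cheap}}\big(\tn{\xi'\cdot a_i}-\Gamma\kappa_i\big)^+\le\Gamma .
\end{equation}
The search succeeds if the conclusion of Lemma~\ref{lem:char} holds.
\end{lemma}
\begin{proof}
Let $A$ be the set of vectors of cheap items. Consider the $N$ points $\theta\in[0,1)^d$ with $MV_j\theta_j\in\Z$ for all $j$. To \emph{test} $\theta$, let $z_i$ be an integer nearest to $\theta\cdot a_i$, and minimize the convex function
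\[
\xi'\mapsto\sum_{i\ \mathrm{cheap}}\big(|\xi'\cdot a_i-z_i|-\Gamma\kappa_i\big)^+\qquad\text{subject to }\|\xi'-\theta\|_*\le d/M .
\]
Accept the minimizer if its value is at most $\Gamma$ and it is not $\sigma$-major. An accepted point satisfies \eqref{eq:found}. Using binary search and prefix sums in each class, and trying all denominators up to $L$, a test takes $\Ot(|A|+L)$ time.

Let $\xi$ be as in Lemma~\ref{lem:char}. After an integer shift, it is within distance $d/M$ of some $\theta$. For this $\theta$ we have $|\xi\cdot a_i-z_i|\le4\tn{\xi\cdot a_i}$. Indeed, the left side equals $\tn{\xi\cdot a_i}$ if that is at most $1/4$, and it is always at most $1$. So the minimum is at most $\Gamma$. The minimizer is within distance $2d/M\le\sigma$ of $\xi$, and it is accepted.

If $|A|<70\Gamma$, test all $N$ points. Otherwise, \eqref{eq:char} shows that at most $7\Gamma\le|A|/10$ cheap items have $\tn{\xi\cdot a_i}\ge1/20$. The others have $\tn{\theta\cdot a_i}\le1/16$. Hence our $\theta$ satisfies $\sum_{a\in A}\cos(2\pi\theta\cdot a)\ge0.7|A|$. Compute these sums for all $\theta$ within $0.1|A|$ by one FFT, and test the points whose computed value is at least $0.6|A|$. The set $A$ embeds in $\prod_j\Z/(MV_j)$, so by Parseval's identity there are at most $4N/|A|$ such points.
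\end{proof}

Run this search for every pivot and every height $D=2^jD_b\le2\sum_i\bar c_i$ with $j\ge1$. All numbers have $\Ot(1)$ bits, so there are at most $K^{d+1}\le L$ searches. For each point $\xi'$ found, output the following branch. Its set $Z$ is that of the pivot. Its light items are the cheap items with $\tn{\xi'\cdot a_i}\le\Gamma/M$. Its vectors are $a_i'=(a_i,z_i)$, where $z_i$ is the integer nearest to $\xi'\cdot a_i$. Finally,
\[
P'=C_2\cdot\{(v,z)\in\R^{d+1}:\|v\|\le1,\ |\xi'\cdot v-z|\le\Gamma/M\}.
\]

\begin{lemma}\label{lem:arith}
If $X$ is not regular, one of these branches serves it. Each child has $\Psi'=O(\Psi/L)$.
\end{lemma}
\begin{proof}
One of the heights satisfies $D/2<\bar c(\Delta')\le D$, and its search succeeds. By \eqref{eq:var}, $\kappa(\Delta')=O(1)$. By \eqref{eq:found}, the sum of $\tn{\xi'\cdot a_i}$ over the cheap flips in $\Delta'$ is $O(\Gamma)$. So only $O(M)$ flips in $\Delta$ are not light. The lifted sum $(v,z)$ of the light flips has $\|v\|=O(M)$ and $|\xi'\cdot v-z|\le O(\Gamma)+E\Gamma/M=O(\Gamma)$. Thus it lies in $MP'$, and $X$ is served.

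Each $v\in\Z^d$ extends to at most one integer point of $P'$, so $V'=O(V)$ by \eqref{eq:child}. Also $\prod_jr_j=O(\Gamma V/M)$. There are three cases.
\begin{itemize}
\item No coordinate is dropped. Then $V'=O(\Gamma V/M)$ and the dimension grows by one. Hence $\Psi'/\Psi=O(\Gamma^{1+\gamma}/M^\gamma)=O(1/\Gamma)$.
\item At least two coordinates are dropped. Then the dimension falls, and $\Psi'/\Psi=O(1/M)$.
\item Exactly one coordinate is dropped. It is a nonzero integer functional $(v,z)\mapsto u\cdot v+qz$ that is bounded on $P'$ by some $r_j<1$. Therefore
\[
\|u+q\xi'\|_*+|q|\Gamma/M\le r_j<1 .
\]
This excludes $q=0$. If $|q|>L$ then $r_j\ge\sigma$. If $1\le|q|\le L$ then $r_j\ge\|\xi'+u/q\|_*>\sigma$, because $\xi'$ is not $\sigma$-major. So $V'=O(\Gamma V/(M\sigma))=O(V/L)$, and the dimension is unchanged.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
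Output both families of branches. The first has $O(K^d)$ members and the second at most $L$. Lemmas~\ref{lem:geo} and~\ref{lem:arith} give both assertions. The time is dominated by the searches, which take $\Ot(L\Gamma N)\le O(MN)$ in total.
\end{proof}

\section{Algorithm for sparse convolution}\label{sec:conv}

This section proves Theorem~\ref{thm:conv}. Its notation is independent of Sections~\ref{sec:algo} and~\ref{sec:decomp}. Logarithms are to base $2$.

Fix an integer $m\ge1$, positive rational probability vectors $\pi$ and $q$ on $\{0,\dots,m\}$, and a number $\beta>0$. Put
\[
\eta=-\sum_j\pi_j\log\pi_j,\qquad\mu=\sum_j\pi_j\log(j+1),\qquad\zeta=\sum_j\pi_j\log\sum_{i\le j}q_i^{-\beta}.
\]
We work in one of two settings:
\begin{itemize}
\item[(A)] $m=1$, $3\mu\le\eta$, and $\chi=(\eta+\mu)/2$;
\item[(B)] $m$ is arbitrary and $\chi=\log(m+1)$.
\end{itemize}
In both, put $\sigma=2\chi-\eta-\mu$ and $\lambda=\sigma+(\eta-\chi)^+$.

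\begin{lemma}\label{lem:general}
Fix $0<\phi<\chi$ and $\eps>0$. For every large multiple $d$ of a suitable constant, an $h$-sparse convolution of length $N$ with $N\le2^{(\chi-\phi)d}$ and $h\le2^{(\chi-\mu+\phi)d}$ can be computed deterministically in time $2^{(\kappa+\eps)d}\ell^{O(1)}$, where
\[
\kappa=\max\Big\{\chi+\phi,\quad\chi+\frac{\chi-\phi}{1+\beta},\quad\frac{\chi-\phi+\lambda+\zeta+\beta\sigma}{1+\beta}\Big\}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:conv} assuming Lemma~\ref{lem:general}]
In both parts we take the least admissible $d$ with $N\le2^{(\chi-\phi)d}$.

(i) Use setting (A) with $\pi=(11/13,\,2/13)$, $q=(6/7,\,1/7)$, $\beta=3/2$, and $\phi=\mu/2$. Then $\mu=2/13$, $\eta=0.61938\ldots$, $\zeta=0.94472\ldots$, and $\sigma=0$. The exponents $\chi-\phi$ and $\chi-\mu+\phi$ both equal $\eta/2$, so the lemma covers dense arrays. The three terms in $\kappa$ are $0.463\ldots$, $0.510\ldots$, and
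\[
\tfrac25(\eta-\mu/2+\zeta)=0.59487\ldots .
\]
So $2\kappa/\eta<1.92089$.

(ii) Use setting (B) with $m$ large. The uniform distribution has $\eta=\chi$ and $0<\chi-\mu<\log e$. So we can choose a strictly decreasing $\pi$, close to uniform, such that $\phi:=(\chi-\mu)/2$ satisfies $\chi-\eta<\phi<1$. Take $q=\pi$. Then
\[
\zeta-\beta\eta=\sum_j\pi_j\log\sum_{i\le j}(\pi_j/\pi_i)^\beta\longrightarrow0\qquad(\beta\to\infty).
\]
Here $\lambda=\sigma=\chi+2\phi-\eta$, so the third term in $\kappa$ equals
\[
\chi+2\phi-\frac{\phi-(\chi-\eta)-(\zeta-\beta\eta)}{1+\beta}.
\]
For large $\beta$, all three terms are smaller than $\chi+2\phi$. The lemma allows sparsity $h_0=2^{3\phi d}$, and $h_0N=\Theta(2^{(\chi+2\phi)d})$. So an $h_0$-sparse convolution takes time $h_0N^{1-\delta}\ell^{O(1)}$ for some $\delta>0$. If $m$ is large enough then $h_0=O(N^\eps)$. For general $h\le N$, split the sparse array into pieces with at most $h_0$ finite entries. The time is $(h+h_0)N^{1-\delta}\ell^{O(1)}$, and $hN^{1-\delta}\le h^{1-\delta}N$.
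\end{proof}

\subsection{Selected coefficients of a product}

The \emph{degree} of a vector $S\in\{0,\dots,m\}^d$ is the sum of its entries. It has \emph{type} $\pi$ if exactly $\pi_jd$ entries equal $j$, for each $j$. For a set $\cW$ of such vectors, let $\down\cW$ be the set of nonnegative integer vectors $T$ with $T\le S$ for some $S\in\cW$. The next lemma uses evaluation and interpolation on a down-set, as in \cite{BHKK,HS}.

\begin{lemma}\label{lem:select}
Let $f,g$ be homogeneous polynomials of degree $k$ in $d$ variables over a commutative $\Q$-algebra. Let $\cW\subseteq\{0,\dots,m\}^d$ consist of vectors of degree $2k$. The coefficients of $x^S$ in $fg$, for all $S\in\cW$, can be computed with $O(d\,|\down\cW|)$ arithmetic operations. Only coefficients of $f$ and $g$ indexed by $\down\cW$ are read.
\end{lemma}
\begin{proof}
Replace every power $x_i^j$ in $f$ and $g$ by the falling factorial $(x_i)_j$, obtaining $\tilde f$ and $\tilde g$. The part of $\tilde f\tilde g$ of top degree is $fg$. Taking the finite difference of order $S$ at the origin gives
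\[
[x^S]fg=\sum_{T\le S}\tilde f(T)\tilde g(T)\prod_i\frac{(-1)^{S_i-T_i}}{T_i!\,(S_i-T_i)!},\qquad\text{where}\quad\tilde f(T)=\sum_{R\le T}f_R\prod_i(T_i)_{R_i}.
\]
Both sums are tensor products of lower triangular maps. They can be evaluated one coordinate at a time without leaving $\down\cW$.
\end{proof}

\begin{lemma}\label{lem:down}
If all vectors of $\cW\subseteq\{0,\dots,m\}^d$ have type $\pi$, then $|\down\cW|\le1/\theta+|\cW|\,\theta^\beta2^{\zeta d}$ for every $\theta>0$.
\end{lemma}
\begin{proof}
Let $q(T)=\prod_iq_{T_i}$. At most $1/\theta$ vectors have $q(T)\ge\theta$. For each $S\in\cW$, the number of other vectors $T\le S$ is at most $\sum_{T\le S}(\theta/q(T))^\beta=\theta^\beta2^{\zeta d}$.
\end{proof}

\subsection{Covering a field by monomials}

Write $d=Bu$, where $B$ is a large constant and all $\pi_ju$ are even integers. Let $Q$ be the least prime with $Q\ge u^22^{\chi u}$. From now on $\Ot$ hides powers of $d$, whose degree may depend on $B$.

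We need the small sample space of \cite{AGHP}. For $k\le Q/2$, let $\cH_k$ be the family of $Q^8$ vectors $r=(\operatorname{Tr}(\omega\theta^i))_{0\le i<k}\in\F_Q^k$, where $\omega,\theta\in\F_{Q^4}$. For a random $r\in\cH_k$ and linearly independent $v,w\in\F_Q^k$,
\begin{equation}\label{eq:bias}
\Pr[r\cdot v=0]\le1/Q+k/Q^4,\qquad\Pr[r\cdot v=r\cdot w=0]\le2/Q^2 .
\end{equation}
To see this, view $v$ and $w$ as polynomials, so that $r\cdot v=\operatorname{Tr}(\omega v(\theta))$. At most $k$ values of $\theta$ have $v(\theta)=0$, and at most $(Q+1)k$ make $v(\theta),w(\theta)$ dependent over $\F_Q$. For the remaining $\theta$, the traces are uniform and independent.

Let $\cS$ be the set of vectors of type $\pi$ in $\{0,\dots,m\}^u$. A \emph{split} of $S\in\cS$ is a pair $(R,R')$ of nonnegative integer vectors of equal degree with $R+R'=S$. Every $S$ has the same number $D$ of splits. The middle layer of a box is a largest one, so $D$ is within a factor $\Ot(1)$ of its upper bound $2^{\mu u}$. Likewise $|\cS|$ is within a factor $\Ot(1)$ of its upper bound $2^{\eta u}$.

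Given $r\in\F_Q^u$, a \emph{shift} $(x,y)\in\F_Q^2$, and $S\in\cS$, define the \emph{part} $\{x+r\cdot R:(R,R')\text{ a split of }S\}$. Its \emph{label} is $x+y+r\cdot S$.

\begin{lemma}\label{lem:tile}
In time $Q^{O(1)}$ we can find $r$, a set $\cS'\subseteq\cS$, and $\Ot(2^{\sigma u})$ shifts whose parts, for $S\in\cS'$, have the following properties. Every part has exactly $D$ elements. For every $z\in\F_Q$, there are $\Ot(2^{\lambda u})$ parts with label $z$, and they cover $\F_Q$.
\end{lemma}
\begin{proof}
It suffices to find $r$ and $\cS'$ such that
\begin{itemize}
\item for each $S\in\cS'$, the $D$ values $r\cdot R$ are distinct;
\item each value $r\cdot S$ is taken at most $1+8|\cS|/Q$ times on $\cS'$;
\item the splits of vectors in $\cS'$ give at least $|\cS|D/2$ distinct pairs $(r\cdot R,r\cdot R')$.
\end{itemize}
Indeed, the greedy algorithm then covers $\F_Q^2$ by $\Ot(Q^2/(|\cS|D))=\Ot(2^{\sigma u})$ translates of this set of pairs. A translate that covers $(v,z-v)$ supplies a part with label $z$ that contains $v$.

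In setting (B), take $r_i=(m+1)^{i-1}$ and $\cS'=\cS$. Then $R\mapsto r\cdot R$ is injective on $\{0,\dots,m\}^u$.

In setting (A), take $r$ at random from $\cH_u$, and fix a split $(R,R')$ of some $S$. For another split $(T,T')$, the vectors $R-T$ and $R'-T'$ are independent unless one is zero or they are equal up to sign. They cannot be equal and nonzero, because $R$ and $R'$ have disjoint supports. So dependence means that $R=T$, $R'=T'$, or $R+R'=T+T'$. Let $k$ be the degree of $R$. Since $|\cS|D=\binom uk\binom{u-k}k$, the number of such splits is at most
\[
2\binom{u-k}{k}+D\le2\sqrt{|\cS|D}+D\le3\cdot2^{\chi u}.
\]
By \eqref{eq:bias}, with probability $1-o(1)$ no other split has the same pair of values. Since $2\mu\le\chi$, with probability $1-o(1)$ the $D$ values for $S$ are distinct. By Markov's inequality, with probability at least $3/4$ at most $8|\cS|/Q$ other vectors share the value $r\cdot S$. So for some $r$, half of all splits have all three properties. Try every $r\in\cH_u$.
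\end{proof}

\subsection{Isolating the witnesses}

\begin{proof}[Proof of Lemma~\ref{lem:general}]
Let $F$ be the sparse array and $G$ the other one, both indexed by $\{0,\dots,N-1\}$. We may assume that their finite entries are nonnegative.

\paragraph*{Scaling.}
Each finite entry of $F\star G$ exceeds twice the corresponding entry of $\lfloor F/2\rfloor\star\lfloor G/2\rfloor$ by $0$, $1$, or $2$. So it suffices to solve the following problem $O(\ell)$ times. Given an array $C$, decide for every $k$ whether it has a \emph{witness}: a pair $(i,j)$ with $i+j=k$ and $F[i]+G[j]=C[k]$. Infinite entries are ignored. A nonzero difference $F[i]+G[j]-C[k]$ has at most $\ell'=O(\ell)$ prime factors.

\paragraph*{Choosing moduli.}
As in \cite{CH}, we choose moduli by counting. Let $P=\lceil2^{\phi d}\rceil$. A \emph{candidate} for $k$ modulo $p$ is a pair with $i+j=k$ and $F[i]+G[j]\equiv C[k]\pmod p$. For each of the first $P$ primes, count the candidates of every $k$ by FFT. Apart from reducing the entries, this takes time $\Ot(NP^2)=\Ot(2^{(\chi+\phi)d})$.

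If $k$ has no witness, then at least half of the primes leave it at most $2h\ell'/P$ candidates. Answer yes for every $k$ that fails this test. For the remaining $k$, greedily choose $O(d)$ primes such that each $k$ has at most $2h\ell'/P$ candidates modulo one of them. We treat each chosen prime $p$, with the indices $k$ assigned to it, separately.

Write $i+2N(F[i]\bmod p)$ and $j+2N(G[j]\bmod p)$ with $B$ digits in base $\lfloor Q/2\rfloor$. This is possible by the choice of $Q$. Regard the digit vectors as points $a_i,b_j\in\F_Q^B$. A pair is a candidate for $k$ exactly when its two integers sum to $k+2N(C[k]\bmod p)$, or to that number plus $2Np$. Listing the possible carries, we get at most $2^{B+1}$ \emph{targets} $z\in\F_Q^B$ for each $k$. The candidates for $k$ are exactly the pairs for which $a_i+b_j$ is one of its targets. Different $k$ have different targets.

\paragraph*{Queries.}
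Let $\psi=(\psi_1,\dots,\psi_l)$ be linearly independent linear functionals on $\F_Q^B$. A \emph{query} for $\psi$ consists of a target $z$ and parts $\Pi_1,\dots,\Pi_l$ from Lemma~\ref{lem:tile}, where $\Pi_s$ has label $\psi_s(z)$. It \emph{contains} the pairs with $a_i+b_j=z$ and $\psi_s(a_i)\in\Pi_s$ for all $s$. Its \emph{load} is the number of these pairs.

\begin{claim}\label{claim:count}
All queries for a given $\psi$, and their loads, can be computed in time $\Ot(2^{\kappa d})$. The same holds after restricting $i$ and $j$ to arbitrary subsets.
\end{claim}
\begin{proof}
Complete $\psi$ to a basis, and write points as $(v_1,\dots,v_l,w)$ with $w\in\F_Q^{B-l}$. Put $d'=lu$. We use polynomials in $d'$ variables over the group algebra $\Q[\F_Q^{B-l}]$, where an operation takes $\Ot(Q^{B-l})$ time by FFT.

Fix $l$ shifts $(x_s,y_s)$. Let $R=(R_1,\dots,R_l)$, where each $R_s\in\{0,\dots,m\}^u$ has half the degree of the vectors in $\cS$. Let the coefficient $f_R$ be the formal sum of those $w$ for which $(x_1+r\cdot R_1,\dots,x_l+r\cdot R_l,w)$ is one of the points $a_i$. All other coefficients of $f$ are zero. Define $g$ in the same way from the $y_s$ and the $b_j$.

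Consider a query whose parts come from these shifts and from vectors $S_1,\dots,S_l$. Within a part, distinct splits give distinct elements. So the load is the coefficient of $x^{(S_1,\dots,S_l)}$ in $fg$, read at the last $B-l$ coordinates of the target. We compute the coefficients that we need by Lemma~\ref{lem:select}. All numbers have $\Ot(1)$ bits.

There are $\Ot(2^{\sigma d'})$ tuples of shifts and $\Ot(N2^{\lambda d'})$ queries in all. By Lemma~\ref{lem:down}, the down-sets have total size $\Ot(2^{\sigma d'}/\theta+N2^{(\lambda+\zeta)d'}\theta^\beta)$. Choosing $\theta$ to balance the two terms bounds the time by
\[
\Ot\Big(2^{\chi(d-d')}\big(N\,2^{(\lambda+\zeta+\beta\sigma)d'}\big)^{1/(1+\beta)}\Big).
\]
This also pays for listing the queries, since a coefficient serves at most $Q^{B-l}$ of them. The exponent is linear in $d'$. At $d'=0$ and $d'=d$ it is bounded by the second and third terms of $\kappa$, times $d$.
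\end{proof}

\paragraph*{Making the loads small.}
Put $\Lambda_0=\max\{Q^2,2h\ell'/P\}$ and $\Lambda_{l+1}=\max\{Q^2,4\Lambda_lD/Q\}$. Call a query for a sequence of length $l$ \emph{light} if its load is at most $\Lambda_l$. For $l=0,\dots,B$ we construct $O(d)^l$ sequences of length $l$ such that every candidate lies in a light query for one of them. For $l=0$ the empty sequence will do.

Take a light query for a sequence $\psi$ of length $l<B$, and let $\Phi$ be the set of points $a_i$ of its pairs. Choose $\psi_{l+1}$ at random from $\cH_B$, and let $n_v$ be the number of points of $\Phi$ that it maps to $v$. By \eqref{eq:bias},
\[
\mathbf E\sum_{v\in\F_Q}\big(n_v-|\Phi|/Q\big)^2\le|\Phi|+B|\Phi|^2/Q^4\le2\Lambda_l^2/Q^2 .
\]
So with probability at least $3/4$, every $n_v$ is at most $4\Lambda_l/Q$. In that case every query that extends ours by one more part is light. These extensions together contain all its pairs, by Lemma~\ref{lem:tile}. Moreover, with probability at least $1-2/Q$ the functional $\psi_{l+1}$ is nonzero on a fixed nonzero vector in the kernel of $\psi$, and hence independent of $\psi$.

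Thus at least half of the $Q^8$ choices work for each light query. We apply Claim~\ref{claim:count} to every independent choice. Then we greedily select $O(d)$ choices such that each light query is handled by one of them. This completes the construction.

\paragraph*{The final test.}
Since $4D\le Q$ and $(h/P)(D/Q)^B\le1$, we have $\Lambda_B=O(Q^2+\ell)$. Consider a light query for one of the sequences of length $B$, belonging to the index $k$. It contains a witness if and only if, for each of the first $\lfloor\Lambda_B\ell'\rfloor+1$ primes $p'$, it contains a pair with $F[i]+G[j]\equiv C[k]\pmod{p'}$. We decide this for all queries at once by applying Claim~\ref{claim:count} to every $p'$ and every pair of residues of $F[i]$ and $G[j]$. Every witness is a candidate, so this answers every $k$.

The total time is $(Q\ell)^{O(1)}\cdot\Ot(2^{\kappa d})$, where the exponent of $Q$ is an absolute constant. Since $Q=\Ot(2^{\chi d/B})$, the lemma follows for large $B$.
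\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AV} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem{AGHP} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures Algorithms}, 1992.

\bibitem{AYZ} N.~Alon, R.~Yuster, and U.~Zwick. Color-coding. \emph{J. ACM}, 1995.

\bibitem{Bel} R.~Bellman. \emph{Dynamic Programming}. Princeton University Press, 1957.

\bibitem{BHKK} A.~Bj\"orklund, T.~Husfeldt, P.~Kaski, and M.~Koivisto. Trimmed Moebius inversion and graphs of bounded degree. \emph{Theory Comput. Syst.}, 2010.

\bibitem{Bri} K.~Bringmann. Knapsack with small items in near-quadratic time. STOC 2024.

\bibitem{BDP} K.~Bringmann, A.~D\"urr, and A.~Polak. Even faster knapsack via rectangular monotone min-plus convolution and balancing. ESA 2024.

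\bibitem{CH} T.~M. Chan and Q.~He. Reducing 3SUM to Convolution-3SUM. SOSA 2020.

\bibitem{CIMY} T.~M. Chan, R.~Itakura, Z.~Ma, and Y.~Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012, 2026.

\bibitem{CLMZ} L.~Chen, J.~Lian, Y.~Mao, and G.~Zhang. Faster algorithms for bounded knapsack and bounded subset sum via fine-grained proximity results. SODA 2024.

\bibitem{CMZa} L.~Chen, Y.~Mao, and G.~Zhang. Subset sum and integer programming feasibility test in near-optimal time. arXiv:2610.12953, 2026.

\bibitem{CMZb} L.~Chen, Y.~Mao, and G.~Zhang. Bounded integer programming in almost $N^{2d}$ time. arXiv:2610.25955, 2026.

\bibitem{CMZc} L.~Chen, Y.~Mao, and G.~Zhang. Bounded integer programming via min-plus convolution (also titled: Even faster algorithms for bounded integer programming). arXiv:2611.24386, 2026.

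\bibitem{CMWW} M.~Cygan, M.~Mucha, K.~W\k{e}grzycki, and M.~W{\l}odarczyk. On problems equivalent to $(\min,+)$-convolution. \emph{ACM Trans. Algorithms}, 2019.

\bibitem{Fast} Faster pseudopolynomial time algorithm for knapsack. arXiv:2612.12790, 2026.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{HX} Q.~He and Z.~Xu. Simple and faster algorithms for knapsack. SOSA 2024.

\bibitem{HS} J.~van der Hoeven and \'E.~Schost. Multi-point evaluation in higher dimensions. \emph{Appl. Algebra Engrg. Comm. Comput.}, 2013.

\bibitem{JR} K.~Jansen and L.~Rohwedder. On integer programming, discrepancy, and convolution. arXiv:1803.04744, 2018.

\bibitem{Jin} C.~Jin. 0-1 knapsack in nearly quadratic time. STOC 2024.

\bibitem{JM} C.~Jin and X.~Mao. Subset sum in almost-linear time. arXiv:2610.20742, 2026.

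\bibitem{KPS} M.~K\"unnemann, R.~Paturi, and S.~Schneider. On the fine-grained complexity of one-dimensional dynamic programming. ICALP 2017.

\bibitem{LLL} A.~K. Lenstra, H.~W. Lenstra, and L.~Lov\'asz. Factoring polynomials with rational coefficients. \emph{Math. Ann.}, 1982.

\bibitem{Pis} D.~Pisinger. Linear time algorithms for knapsack problems with bounded weights. \emph{J. Algorithms}, 1999.

\bibitem{PRW} A.~Polak, L.~Rohwedder, and K.~W\k{e}grzycki. Knapsack and subset sum with small items. ICALP 2021.

\bibitem{Vau} T.~Vaughn. Simpler algorithms for knapsack, subset sum, and min-plus convolution. arXiv:2609.37449, 2026.

\bibitem{Wang} Wang. A faster deterministic 3SUM solver and its weighted-cache optimization limit. 2026. Cited from \cite{Zhou,CMZc}.

\bibitem{Zhou} H.~Zhou. Bounded knapsack in truly subquadratic time. arXiv:2611.15792, 2026.

\end{thebibliography}

\appendix

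\section{Omitted proof of Lemma~\ref{lem:ties}}\label{app:ties}

Number the items $1,\dots,\hat n$ so that every class is consecutive and in its given order. Let $R=3(d+1)!\,V\hat n^d$ and put
\[
\hat c_i=R^{d+2}c_i+\sum_{j=0}^dR^ji^j .
\]
The added term is a strictly increasing polynomial in $i$, and its prefix sums are given by the power-sum formulas. Its sum over all items is less than $R^{d+2}$, so strict inequalities between the costs of sets are preserved.

Suppose that $d+1$ items satisfy $\hat c_i=\lambda\cdot a_i$. By Cramer's rule their vectors satisfy a nontrivial integer relation $\sum_i\alpha_ia_i=0$ with $|\alpha_i|\le d!\,V$. Then $\sum_i\alpha_i\hat c_i=0$. Each integer $\sum_i\alpha_ii^j$ with $0\le j\le d$ has absolute value less than $R/2$. Reducing modulo successive powers of $R$ shows that all these integers vanish. The Vandermonde determinant then forces $\alpha=0$, a contradiction. \qed

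\end{document}
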